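# A 1.319-Approximation Algorithm for the Steiner Tree Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.319-approximation algorithm for the Steiner tree problem in general graphs. The best previous ratio was $\ln 4+\varepsilon\approx1.386$, due to Byrka, Grandoni, Rothvoß and Sanità (2010). We use the partitions formed by Kruskal's algorithm to reduce the problem to instances with a single distance scale. On such instances a set-partition LP can replace the connectivity constraints. We round this LP using a new inequality, which bounds the cost of connecting a random subset of the leaves of a tree in terms of the tree's loss.

## 1. Introduction

An instance of the Steiner tree problem is a connected undirected graph $G$ with rational edge costs $c\ge0$ and a set $R$ of terminals. We seek a cheapest edge set that connects all terminals. Its cost is denoted by $\mathrm{opt}$.

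### Previous results

A minimum spanning tree on the terminals gives ratio 2. Zelikovsky [16] obtained $11/6$. A series of improvements led to the ratio $1+\frac{\ln3}{2}+\varepsilon\approx1.55$ of Robins and Zelikovsky [13].

In 2010, Byrka, Grandoni, Rothvoß and Sanità [4] obtained $\ln4+\varepsilon\approx1.386$. The same ratio was later reached by a matroid argument (Goemans, Olver, Rothvoß and Zenklusen [8]) and by local search (Traub and Zenklusen [15]). Whether $\ln 4$ can be beaten has remained open, and papers from late 2026 still cite it as the best known ratio [1, 11]. Approximation within $96/95$ is NP-hard [6].

### New result

Let $\sigma=0.3982\ldots$ be the root in $(0,1)$ of $\ln(1/\sigma)=1-\sigma^2/2$, and put
$$\rho=\sigma+\ln\frac1\sigma=1+\sigma-\frac{\sigma^2}{2}=1.3189\ldots$$

**Theorem 1.** *For every fixed $\varepsilon>0$, the Steiner tree problem has a deterministic polynomial-time $(\rho+\varepsilon)$-approximation algorithm. In particular, it has a $1.319$-approximation algorithm.*

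### Approach and credits

We start from two ideas of Könemann, Pritchard and Tan [10], who used them to reinterpret the Robins–Zelikovsky algorithm.

The first is to view Kruskal's algorithm as a partition that coarsens over time, and to measure a Steiner component by how far it can reduce the number of parts. In Section 3 we use this count to cut the time axis into bands that can be solved separately. Within a band, large trees can be joined at negligible cost. It therefore suffices to partition the terminals into trees of large constant size (Section 4).

The second is to trade the cost of simple terminal-to-terminal connections against the *loss* of a Steiner tree, a notion due to Karpinski and Zelikovsky [9]. When every component of $G\setminus R$ has at most four vertices, [10, Section 4] proves $\mathrm{mst}\le2\,\mathrm{opt}-\mathrm{loss}$ and deduces the ratio $1+1/e$. That inequality fails for deep trees. Our Theorem 4(b) is an analogue for random sets of leaves, and it holds for every tree.

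Sampling components in proportion to LP values comes from [4], and the construction in Section 6.3 extends the witness trees of that paper. Exponential clocks were used to round set cover in [3]. Theorem 4(a) is the loss-contraction argument of [13], which was combined with sampling in [5]. Lemma 6 is a special case of the third-order correlation inequality studied by Richards [12] and Sahi [14], and we prove the case we need. We also use the standard shifting technique and the method of conditional expectations.

## 2. Preliminaries

Let $d$ denote shortest-path distance. After contracting zero-cost edges, we may assume that distinct terminals are at positive distance and that $|R|\ge2$. We use three known results.

* **Borchers–Du [2].** For every integer $j\ge1$ there is a finite family $\mathcal K$ of subtrees of $G$ with the following properties. Each $K\in\mathcal K$ contains a designated set $R(K)$ of between $2$ and $2^j$ terminals. The hypergraph on $R$ with edges $R(K)$ is connected. Finally, $\sum_K c(K)\le(1+1/j)\,\mathrm{opt}$.
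* **Dreyfus–Wagner [7].** Instances with a bounded number of terminals can be solved exactly in polynomial time.
* **Harris's inequality.** Two increasing functions of finitely many independent bits have nonnegative covariance.

**Binary form.** A *binary $(r,S)$-tree* is a tree rooted at $r$ in which $r$ has one child, the childless vertices (*leaves*) are the elements of $S$, and every other vertex has two children. We call these other vertices *inner*.

Any tree containing a vertex $r$ and a nonempty vertex set $S$ can be put in this form without increasing its cost:

1. Replace $r$ and each vertex of $S$ by a pendant copy attached by a zero-cost edge.
2. Repeatedly delete all other vertices of degree one.
3. Split vertices of degree above three using zero-cost edges, and suppress vertices of degree two.

Each edge set of the new tree corresponds to an edge set of the old tree that has the same cost and makes at least the same connections among $S\cup\{r\}$.

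## 3. Reduction to a single scale

For $\tau>0$, let $\pi_\tau$ be the partition of $R$ into the connected components of the graph on $R$ with edges $\{uv:d(u,v)\le\tau\}$. This is Kruskal's partition at time $\tau$. The definition gives the following fact.

> **(J)** A partition $\pi'$ that refines $\pi_\tau$ can be merged into $\pi_\tau$ using $|\pi'|-|\pi_\tau|$ paths, each of cost at most $\tau$.

Call an instance **$M$-flat with scale $D$** if distinct terminals are at distance at least $D/M$ and $\pi_D=\{R\}$.

**Lemma 2.** *Suppose that for every fixed $M$ there is a deterministic polynomial-time $\beta$-approximation for $M$-flat instances with given scale. Then for every $\delta>0$ there is a deterministic polynomial-time $(1+\delta)\beta$-approximation for all instances.*

*Proof.* Fix positive integers $j$ and $m$, and put $k=2^j$ and $M=2^m$. For a shift $s\in\{0,\dots,m-1\}$, let $D_i=2^{s+im}$ for $i\in\mathbb Z$.

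For each $i$, and each part $P$ of $\pi_{D_{i+1}}$ that is not a part of $\pi_{D_i}$, define an instance $I_{i,P}$ as follows. In $G$, identify each part of $\pi_{D_i}$ inside $P$ to a single vertex. These vertices are the terminals of $I_{i,P}$.

This instance is $M$-flat with scale $D_{i+1}$. Indeed, a path between two of its terminals contains a path of $G$ between different parts of $\pi_{D_i}$, so it costs more than $D_i$. The second condition holds because $P$ is a part of $\pi_{D_{i+1}}$.

There are at most $|R|-1$ such instances for each shift, and Kruskal's algorithm finds them. The union of any solutions to them connects $R$. To see this, start from an $i$ for which $\pi_{D_i}$ consists of singletons, and note by induction on $i$ that the union connects every part of $\pi_{D_i}$.

The algorithm approximates all these instances and returns the cheapest union over the $m$ shifts. It remains to bound the sum of their optima.

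Take the Borchers–Du family $\mathcal K$ for $j$. For fixed $s$ and $i$, let
$$\mathcal K_i=\{K:D_i<c(K)\le D_{i+1}\},\qquad n_i=|\{K:c(K)>D_{i+1}\}|.$$
Obtain $\pi'$ from $\pi_{D_i}$ by merging, for each $K\in\mathcal K_i$, the parts that meet $R(K)$.

The terminals of $R(K)$ are pairwise within distance $c(K)$. Hence $\pi'$ refines $\pi_{D_{i+1}}$, and every $R(K)$ with $c(K)\le D_{i+1}$ lies in one part of $\pi'$. Each of the other $n_i$ trees can reduce the number of parts by at most $k-1$. Since the whole hypergraph is connected,
$$|\pi'|-1\le(k-1)n_i.$$
By (J), the trees in $\mathcal K_i$ together with at most $kn_i$ paths solve all the instances $I_{i,P}$. Each tree or path serves a single $P$, so
$$\sum_P\mathrm{opt}(I_{i,P})\le\sum_{K\in\mathcal K_i}c(K)+k\,n_iD_{i+1}.$$
Summing over $i$ gives
$$\sum_{i,P}\mathrm{opt}(I_{i,P})\le\sum_{K\in\mathcal K}\Big(c(K)+k\sum_{i:\,D_i<c(K)}D_i\Big).$$

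As $s$ and $i$ vary, $D_i$ takes each integer power of two exactly once. The powers of two below $c(K)$ sum to less than $2c(K)$. So for some shift the right-hand side is at most
$$(1+2k/m)(1+1/j)\,\mathrm{opt}.$$
Choose $j$ and then $m$ large enough. ∎

## 4. A set-partition LP for flat instances

Fix an $M$-flat instance with scale $D$ and $n\ge2$ terminals. Doubling an optimal tree gives a closed walk through all terminals, so
$$2\,\mathrm{opt}\ge nD/M.\tag{1}$$

Let $G^+$ be $G$ with a new vertex $r$, joined to every terminal by an edge of cost $D$. **It suffices to connect every terminal to $r$ in $G^+$.** Indeed, suppose such a solution uses $g$ edges at $r$. Deleting them saves $gD$ and leaves the terminals in at most $g$ components. By (J), these components can be joined in $G$ at cost at most $(g-1)D$.

Fix an integer $h\ge2$. If $n<h$, we solve the instance exactly, so assume $n\ge h$. Let $\mathcal S$ be the family of nonempty subsets of $R$ of size at most $2h$. For each $S\in\mathcal S$, compute a cheapest tree $T_S$ of $G^+$ containing $S\cup\{r\}$, and put it in binary $(r,S)$ form. Solve the polynomial-size linear program
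$$\mathrm{LP}=\min\Big\{\sum_{S\in\mathcal S}c(T_S)\,z_S\ :\ \sum_{S\ni v}z_S=1\ \text{ for all }v\in R,\quad z\ge0\Big\}.$$

**Lemma 3.** $\mathrm{LP}\le(1+4M/h)\,\mathrm{opt}$.

*Proof.* Put an optimal Steiner tree in binary form, with an arbitrary root and leaf set $R$. While at least $h$ terminals remain, cut off the subtree of a lowest vertex that has at least $h$ remaining terminals below it. This subtree contains at most $2h$ terminals. Any terminals left at the end form one more group.

This partitions $R$ into at most $n/h+1\le2n/h$ members of $\mathcal S$, spanned by edge-disjoint subtrees. Adding one edge to $r$ for each group shows that $\mathrm{LP}\le\mathrm{opt}+2nD/h$. Now apply (1). ∎

## 5. Rounding

### 5.1 The tree inequality

Let $T$ be a binary $(r,S)$-tree. For $U\subseteq S$, define
$$f_T(U)=\min\{c(F):F\subseteq E(T)\text{ connects each vertex of }U\text{ to some vertex of }\{r\}\cup(S\setminus U)\}.$$
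This is the cost of connecting $U$ to $r$ using $T$, when the other leaves are already connected to $r$. The **loss** of $T$ is the minimum cost of an edge set that connects every inner vertex to some vertex of $S\cup\{r\}$.

Let $\omega=(\omega_j)$ be a finite family of independent bits. For a set $N$ of indices, the **void indicator** $V_N$ equals 1 if $\omega_j=0$ for all $j\in N$, and equals 0 otherwise. Void indicators are decreasing in $\omega$, and $V_NV_{N'}=V_{N\cup N'}$.

A random set $U\subseteq S$ is **$q$-void** if, for every $v\in S$, the indicator of $v\in U$ is a void indicator with mean $q$. The index sets of different leaves may overlap arbitrarily.

**Theorem 4.** *Let $T$ be a binary $(r,S)$-tree with cost $C$ and loss $\ell$. Let $U\subseteq S$ be $q$-void, where $0<q<1$. Then:*

*(a) $\mathbb E f_T(U)\le \ell+q(C-\ell)$.*

*(b) If $q\le\frac12$, then $\mathbb E f_T(U)\le q\ell+(2q-q^2)(C-\ell)$.*

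We prove Theorem 4 in Section 6. First we deduce Theorem 1 from it.

### 5.2 The algorithm

Let $z$ be an optimal LP solution, and write $f_S=f_{T_S}$. In this subsection, $S$ and $S'$ range over the support of $z$.

**Lemma 5.** *In deterministic polynomial time, we can connect all terminals to $r$ in $G^+$ at cost at most $\rho\cdot\mathrm{LP}$.*

*Proof.* Give each $S$ an independent exponential clock of rate $z_S$. Let $U_t$ be the set of terminals that lie in no set whose clock has rung by time $t$. Use the bits "the clock of $S$ has rung by time $t$". The LP constraints then show that $U_t$ is $e^{-t}$-void. For $W\subseteq R$, define the potential
$$\Psi(W)=\sum_S z_S\int_0^\infty\mathbb E f_S(S\cap W\cap U_t)\,dt .$$

*The initial potential.* Fix $S$, and let $C$ and $\ell$ be the cost and loss of $T_S$. Substitute $q=e^{-t}$. Apply Theorem 4(b) for $q\le\sigma$ and Theorem 4(a) for $q>\sigma$:
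$$
\begin{aligned}
\int_0^\infty\mathbb E f_S(S\cap U_t)\,dt
&\le\int_0^\sigma\big(\ell+(2-q)(C-\ell)\big)\,dq+\int_\sigma^1\Big(\frac{\ell}{q}+C-\ell\Big)\,dq\\
&=\Big(\sigma+\ln\frac1\sigma\Big)\ell+\Big(1+\sigma-\frac{\sigma^2}2\Big)(C-\ell)=\rho C.
\end{aligned}
$$
Hence $\Psi(R)\le\rho\cdot\mathrm{LP}$. Also $\Psi(\emptyset)=0$.

*Computing the potential.* The binary tree $T_S$ has fewer than $4h$ edges, so $f_S$ can be tabulated by enumeration. Since $f_S(\emptyset)=0$, Möbius inversion gives numbers $\hat f_S(Q)$ such that
$$f_S(U)=\sum_{\emptyset\ne Q\subseteq U}\hat f_S(Q)\qquad\text{for all }U\subseteq S.$$
For nonempty $Q$, put $\lambda(Q)=\sum_{S':\,S'\cap Q\ne\emptyset}z_{S'}\ge1$. Then $\Pr[Q\subseteq U_t]=e^{-t\lambda(Q)}$, so
$$\Psi(W)=\sum_S z_S\sum_{\emptyset\ne Q\subseteq S\cap W}\frac{\hat f_S(Q)}{\lambda(Q)}.\tag{2}$$
Thus $\Psi(W)$ can be evaluated exactly in polynomial time.

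*One step.* Replacing $W$ by $W\setminus S'$ removes from (2) exactly the terms with $Q\cap S'\neq\emptyset$. Therefore
$$\sum_{S'}z_{S'}\big(\Psi(W)-\Psi(W\setminus S')\big)=\sum_S z_S\sum_{\emptyset\ne Q\subseteq S\cap W}\hat f_S(Q)=\sum_S z_S\,f_S(S\cap W).$$
Sets disjoint from $W$ contribute zero to both sides. So whenever $W\neq\emptyset$, some $S$ that meets $W$ satisfies
$$f_S(S\cap W)\le\Psi(W)-\Psi(W\setminus S).\tag{3}$$

*The algorithm.* Start with $W=R$. While $W\ne\emptyset$, do the following:

1. Find a set $S$ that meets $W$ and satisfies (3).
2. Buy an edge set attaining $f_S(S\cap W)$.
3. Replace $W$ by $W\setminus S$.

By induction, every terminal outside $W$ is connected to $r$. There are at most $n$ steps. By (3), their total cost is at most $\Psi(R)$. ∎

**Proof of Theorem 1.** Given $\delta>0$ and $M$, take $h\ge\max\{2,4M/\delta\}$. Lemmas 3 and 5 give a $(1+\delta)\rho$-approximation for $M$-flat instances. Lemma 2 then gives a $(1+\delta)^2\rho$-approximation for all instances. ∎

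## 6. Proof of Theorem 4

### 6.1 Part (a)

Take an inclusion-minimal edge set $F_0$ attaining the loss. Every component of $(V(T),F_0)$ contains exactly one vertex of $S\cup\{r\}$. If a component contained two, we could delete an edge on the path between them.

Contracting $F_0$ therefore gives a tree on $S\cup\{r\}$ of cost $C-\ell$. Root it at $r$. Take $F_0$ together with the parent edge, in the contracted tree, of each $v\in U$. This edge set is feasible for $f_T(U)$, and its expected cost is $\ell+q(C-\ell)$. ∎

### 6.2 A correlation inequality

**Lemma 6.** *Let $A=1-V_N$ and $B=1-V_{N'}$, and let $H\ge0$ be an increasing function of $\omega$. Then $\mathrm{Cov}(A,B)$, $\mathrm{Cov}(B,AH)$ and $\mathrm{Cov}(A,BH)$ are nonnegative, and*
$$\mathrm{Cov}(B,AH)+\mathrm{Cov}(A,BH)\ge\mathbb E[H]\,\mathrm{Cov}(A,B).$$

*Proof.* Nonnegativity follows from Harris's inequality.

Let $\xi_0,\xi_1,\xi_2$ indicate that some bit equals 1 in $N\cap N'$, $N\setminus N'$ and $N'\setminus N$, respectively. These indicators are independent. Write $u_i=\mathbb E\xi_i$ and $\bar u_i=1-u_i$. Then $A=\xi_0\vee\xi_1$ and $B=\xi_0\vee\xi_2$, and
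$$\mathrm{Cov}(A,B)=u_0\bar u_0\bar u_1\bar u_2.$$
If this is zero, we are done. So assume $0<u_0<1$.

Let $\mathbb E_0$ denote expectation conditional on $\xi_0=0$. The bits remain independent under this conditioning. Put
$$g=\mathbb E[H\mid\xi_0=1],\qquad w_1=\mathbb E_0[H\xi_1(1-\xi_2)],\qquad w_2=\mathbb E_0[H\xi_2(1-\xi_1)].$$
Harris's inequality gives $g\ge\mathbb E H\ge\mathbb E_0H$ and $w_1\le\bar u_2\,\mathbb E_0[H\xi_1]$. Hence
$$
\begin{aligned}
\mathrm{Cov}(B,AH)&=\mathbb E[1-B]\,\mathbb E[AH]-\mathbb E[(1-B)AH]\\
&=\bar u_0\bar u_2\big(u_0g+\bar u_0\,\mathbb E_0[H\xi_1]\big)-\bar u_0w_1\\
&\ge u_0\bar u_0(\bar u_2g-w_1).
\end{aligned}
$$
Symmetrically, $\mathrm{Cov}(A,BH)\ge u_0\bar u_0(\bar u_1g-w_2)$. By Harris's inequality again,
$$w_1+w_2\le\mathbb E_0[H(1-\xi_1\xi_2)]\le(1-u_1u_2)\,g.$$
Since $\bar u_1+\bar u_2-(1-u_1u_2)=\bar u_1\bar u_2$, the two covariances sum to at least $g\,\mathrm{Cov}(A,B)$. Finally, $g\ge\mathbb EH$. ∎

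### 6.3 A random edge set

For the rest of Section 6, fix $0<q\le\frac12$ and put
$$\kappa=2-q,\qquad x_*=q/\kappa.$$
For $v\ne r$, let $e_v$ be the edge from $v$ to its parent, and let $c_v$ be its cost. Let $v_0$ be the child of $r$.

For each $v\neq r$ we define two random bits. Informally, $X_v=1$ means that $v$ seeks a connection upwards, and $Y_v=1$ means that the parent of $v$ asks for a connection downwards through $v$. We buy
$$F=\{e_v:X_v\vee Y_v=1\}.$$

Each inner vertex $p$ has a *coin*, independent of $\omega$ and of all other coins. The coin selects one child as the *lead* and selects a *mode*, COPY or AND.

For a leaf $v$, let $X_v$ be the indicator of $v\in U$. Set $Y_{v_0}=0$. If $p$ has lead $a$ and other child $b$, use these rules:

| mode | $X_p$ | $Y_a$ | $Y_b$ |
|---|---|---|---|
| COPY | $X_a$ | $Y_p\vee X_b$ | $0$ |
| AND | $X_aX_b$ | $Y_p\vee X_b$ | $X_a$ |

The rules determine the $X_v$ from the bottom up, and then the $Y_v$ from the top down.

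**Lemma 7.** *For every outcome, $F$ is feasible for $f_T(U)$.*

*Proof.* Call a vertex *grounded* if $F$ connects it to $\{r\}\cup(S\setminus U)$.

*Step 1: if $X_p=0$ and $Y_p=1$, then $p$ is grounded.* We use induction from the leaves. If $p$ is a leaf, then $p\notin U$. Otherwise let $a$ be its lead and $b$ its other child.

* If $X_a=0$, then $Y_a=1$ because $Y_p=1$.
* If $X_a=1$, then the mode is AND and $X_b=0$, and so $Y_b=1$.

In both cases some child $v$ has $X_v=0$ and $Y_v=1$. This child is grounded by induction, and $e_v\in F$.

*Step 2: if $X_v=1$, then $v$ is grounded.* We use induction from the root. Since $e_v\in F$, it suffices to show that the parent $p$ of $v$ is grounded. This is clear if $p=r$, and it holds by induction if $X_p=1$. So suppose that $X_p=0$, and let $a$ be the lead of $p$ and $b$ its other child.

* If $v=a$, then the mode is AND, $X_b=0$ and $Y_b=1$.
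* If $v=b$, then in either mode $X_a=X_p=0$ and $Y_a=1$.

In both cases Step 1 grounds the sibling of $v$, and the sibling's edge to $p$ lies in $F$.

Applying Step 2 to the leaves in $U$ proves the lemma. ∎

### 6.4 The distributions of the coins

Write $x_v=\mathbb E X_v$. From now on, expectations are over both $\omega$ and the coins. We choose the distributions of the coins from the bottom up, maintaining
$$x_*\le x_v\le q.$$
This holds at the leaves, where $x_v=q$.

Let $p$ have children $a$ and $b$, and let $x_{ab}=\mathbb E[X_aX_b]$. We will arrange that
$$x_p=\max\{x_*,x_{ab}\}.$$
This value satisfies
$$x_{ab}\le x_p\le\min\{x_a,x_b\}.\tag{4}$$
Define
$$m_p=x_a+x_b-x_p,\qquad\Delta_a=\kappa x_a-m_p,\qquad\Delta_b=\kappa x_b-m_p.$$
We have
$$\Delta_a=(1-q)x_a+x_p-x_b\ge(1-q)x_*+x_*-q=0,$$
and likewise $\Delta_b\ge0$. So there are $\gamma_a,\gamma_b\ge0$ with sum 1 such that
$$\Delta_a=\gamma_a(\Delta_a+\Delta_b),\qquad\Delta_b=\gamma_b(\Delta_a+\Delta_b).$$

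The coin at $p$ makes $v\in\{a,b\}$ the lead with probability $\gamma_v$. Given lead $v$, it selects AND with a probability $\alpha_v$ satisfying
$$\alpha_vx_{ab}+(1-\alpha_v)x_v=x_p.\tag{5}$$
Such an $\alpha_v\in[0,1]$ exists by (4). If $x_{ab}\ge x_*$, we take $\alpha_a=\alpha_b=1$. By (5), $\mathbb EX_p$ has the intended value.

The rules have two further properties, both immediate by induction.

* **(P1)** Once all coins are fixed, every $X_v$ is a void indicator and every $Y_v$ is a decreasing function of $\omega$.
* **(P2)** Apart from $\omega$, the bit $X_v$ depends only on coins in the subtree rooted at $v$, and $Y_v$ depends only on coins outside that subtree.

### 6.5 The probability of buying an edge

Let $L_v=\Pr[e_v\in F]=\mathbb E[X_v\vee Y_v]$.

**Lemma 8.** *Let $p$ be an inner vertex with children $a$ and $b$, and suppose that $L_p\le\kappa x_p$. Then*
$$L_a\le\kappa x_a-\gamma_a(\kappa x_p-q),$$
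*and the same holds for $b$.*

*Proof.* By (P2), the coin at $p$ is independent of $(X_a,X_b,Y_p)$. Put $\Lambda=\mathbb E[X_a\vee X_b\vee Y_p]$.

Given that $a$ is the lead, $e_a$ is bought with probability $\Lambda$. Given that $b$ is the lead, (5) shows that $e_a$ is bought with probability $x_a+\alpha_b(x_b-x_{ab})=m_p$. Hence
$$L_a=m_p+\gamma_a(\Lambda-m_p).$$
It suffices to prove
$$\Lambda+m_p\le\kappa(x_a+x_b)-(\kappa x_p-q).\tag{6}$$
Indeed, (6) says that $\Lambda-m_p\le\Delta_a+\Delta_b-(\kappa x_p-q)$. This gives $L_a\le m_p+\Delta_a-\gamma_a(\kappa x_p-q)$, which is the claim.

**Case 1: $x_{ab}\ge x_*$.** Here $X_p=X_aX_b$ and $x_p=x_{ab}$. Therefore
$$\Lambda\le L_p+\Pr[X_a\ne X_b]\le\kappa x_p+x_a+x_b-2x_p.$$
Using $q\le\frac12$ and $x_a,x_b,x_p\le q$, we obtain
$$\Lambda+m_p+\kappa x_p-\kappa(x_a+x_b)\le q(x_a+x_b)+(1-2q)x_p\le q.$$
This is (6).

**Case 2: $x_{ab}<x_*$.** Here $x_p=x_*$, so $\kappa x_p=q$. Put
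$$A=1-X_a,\qquad B=1-X_b,\qquad Z=1-X_p,\qquad H=1-Y_p,$$
and let $\eta=\mathbb E[ABH]=1-\Lambda$.

By (P1), the inequalities of Lemma 6 hold for $A,B,H$ once the coins are fixed. By (P2), these three variables depend on disjoint sets of coins. When the covariances are expanded, every term is a product of expectations in which each of $A,B,H$ occurs at most once. Averaging such a product over the coins therefore averages each factor separately. So the inequalities of Lemma 6 also hold with expectations taken over both $\omega$ and the coins.

We claim that
$$\eta\,\mathbb E[Z]\ge\mathbb E[A]\,\mathbb E[B]\,\mathbb E[ZH].\tag{7}$$
Let $\nu=\min\{\mathbb EA,\mathbb EB\}$.

Suppose first that $\eta\ge\nu\,\mathbb EH$. By (4) we have $\mathbb EZ\ge\max\{\mathbb EA,\mathbb EB\}$, and clearly $\mathbb EH\ge\mathbb E[ZH]$. So (7) follows.

Now suppose that $\eta<\nu\,\mathbb EH$. Condition on the coin at $p$. This does not change the law of $(A,B,H)$, and it makes $Z$ equal to $A$, $B$ or $A+B-AB$. The left side of (7) minus the right side is then as follows.

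* For $Z=A$, it is $\mathbb E[A]\,\mathrm{Cov}(B,AH)\ge0$.
* For $Z=B$, it is $\mathbb E[B]\,\mathrm{Cov}(A,BH)\ge0$.
* For $Z=A+B-AB$, it is
$$\mathbb E[A]\,\mathrm{Cov}(B,AH)+\mathbb E[B]\,\mathrm{Cov}(A,BH)-\eta\,\mathrm{Cov}(A,B).$$
By Lemma 6, this is at least $(\nu\,\mathbb EH-\eta)\,\mathrm{Cov}(A,B)\ge0$.

Both sides of (7) are linear in $Z$, so averaging over the coin at $p$ proves (7).

We have $\mathbb E[ZH]=1-L_p\ge1-q$ and $\mathbb EZ=1-x_*=2(1-q)/\kappa$. So (7) gives
$$1-\Lambda=\eta\ge\frac\kappa2(1-x_a)(1-x_b).$$
Consequently,
$$
\begin{aligned}
\kappa(x_a+x_b)-m_p-\Lambda
&\ge(\kappa-1)(x_a+x_b)+x_*-1+\frac\kappa2(1-x_a)(1-x_b)\\
&=\frac\kappa2x_ax_b-\frac q2(x_a+x_b)+\frac{q^2}{2\kappa}\\
&=\frac\kappa2(x_a-x_*)(x_b-x_*)\ \ge\ 0.
\end{aligned}
$$
Since $\kappa x_p=q$, this is (6). ∎

At the top of the tree, $L_{v_0}=x_{v_0}\le\kappa x_{v_0}$. Since $\kappa x_p\ge q$, the conclusion of Lemma 8 implies its hypothesis for both children. By induction from the root, the conclusion of Lemma 8 holds at every inner vertex.

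### 6.6 Comparison with the loss

For $v\ne r$, let $p(v)$ be the parent of $v$, and define
$$\mu_v=\frac{\kappa x_v-q}{q(1-q)}\in[0,1].$$
Also set $\mu_r=0$ and $\gamma_{v_0}=1$. Leaves have $\mu_v=1$, and (4) gives $\mu_{p(v)}\le\mu_v$. The bounds of Section 6.5 now read
$$L_v\le q+q(1-q)\big(\mu_v-\gamma_v\mu_{p(v)}\big)\qquad\text{for all }v\ne r.\tag{8}$$

We use the numbers $\mu_v$ to build a candidate for the loss. Choose $\theta$ uniformly from $(0,1]$. Each inner vertex $v$ selects one edge:

* If $\mu_v<\theta$, it selects $e_v$.
* If $\mu_v\ge\theta$, it selects the edge to one child, choosing child $a$ with probability $\gamma_a$.

The values $\mu$ do not decrease down the tree. So the selected edges lead from a vertex of the first kind up to $r$, and from a vertex of the second kind down to a leaf. Their total cost is therefore always at least $\ell$.

The edge $e_v$ is selected with probability $1-\mu_v+\gamma_v\mu_{p(v)}$. Taking expectations gives
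$$\sum_{v\ne r}c_v\big(\mu_v-\gamma_v\mu_{p(v)}\big)\le C-\ell.$$
Combining this with Lemma 7 and (8), we get
$$\mathbb Ef_T(U)\le\sum_{v\ne r}c_vL_v\le qC+q(1-q)(C-\ell)=q\ell+(2q-q^2)(C-\ell).$$
This proves Theorem 4(b), and completes the proof of Theorem 1. ∎

## 7. Remarks

The running time is polynomial for each fixed $\varepsilon$, but its exponent is $2^{2^{O(1/\varepsilon)}}$, so the algorithm is not practical.

The guarantee is relative to $\mathrm{opt}$. We do not claim a new bound on the integrality gap of the partition relaxation of [10]. The ratio $73/60+\varepsilon$ for quasi-bipartite graphs [4] is also not improved.
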